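\documentclass[12pt]{amsart}
\usepackage{fullpage,amssymb,enumerate,url}

\newcommand{\Aff}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Kbar}{{\overline{K}}}
\newcommand{\Car}{\mathsf{C}}
\newcommand{\defi}[1]{\textsf{#1}}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Pic}{Pic}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\begin{document}

\title[The Noether--Lefschetz locus in positive characteristic]{Large components of the Noether--Lefschetz locus \\ in positive characteristic}
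\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 14C22; Secondary 14G17, 14J70, 13D40.}
\keywords{Noether--Lefschetz locus, Picard group, Cartier operator, Hilbert function}

\begin{abstract}
We prove the explicit Noether--Lefschetz theorem of Green and Voisin in every positive characteristic:
a family of smooth surfaces of degree $d\ge 4$ in $\PP^3$ with generic Picard number greater than $1$ has codimension at least $d-3$,
and for $d\ge5$ the codimension exceeds $2d-7$ unless the surfaces contain a line or a conic.
For a family of codimension $c\le d^2/36$, we show that the hyperplane class and the components of one curve of degree at most $2c/d$ generate the Picard group up to finite index.
The proofs use connections with poles and the Cartier operator in place of Hodge theory.
\end{abstract}

\maketitle

\section{Introduction}\label{S:introduction}

The Noether--Lefschetz theorem says that a surface of degree $d\ge4$ in $\PP^3$ containing a curve that is not a complete intersection is special, but it does not say how special.
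Over $\C$, Hodge theory identifies the largest families of such surfaces.
Here we identify them in characteristic $p$, with no restriction on $p$ or $d$.

\subsection{Lines and conics}

Let $k$ be an algebraically closed field, and let $d\ge4$.
Let $U$ be the open subset of $|\OO_{\PP^3}(d)|$ parametrizing smooth surfaces.
Subvarieties of $U$ will be closed and irreducible.
For a subvariety $B\subset U$, let $X_B$ be the geometric generic fiber of the universal surface over $B$, and let $H\in\Pic X_B$ be the hyperplane class.
Call $B$ a \defi{Noether--Lefschetz subvariety} if $\Pic X_B$ has rank at least $2$, and a \defi{Noether--Lefschetz component} if $B$ is maximal with this property.
The surfaces containing a line form a Noether--Lefschetz subvariety $\Sigma_1$ of codimension $d-3$, and those containing a conic form one, $\Sigma_2$, of codimension $2d-7$ (Lemma~\ref{L:plane curves}).
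The complex case was settled by Green and Voisin:

\begin{theorem}[\cite{Gre88,Gre89,Voi88,Voi89}]\label{T:complex}
Let $k=\C$, and let $B$ be a Noether--Lefschetz subvariety.
Then $\codim B\ge d-3$.
If $d\ge5$ and $\codim B\le 2d-7$, then $B\subset\Sigma_1$ or $B=\Sigma_2$.
\end{theorem}

\begin{remark}
In characteristic $p$, Deligne proved that $U$ itself is not a Noether--Lefschetz subvariety \cite[Expos\'e~XIX]{SGA7}, and Ji extended this to other threefolds \cite{Ji24}.
These results give $\codim B\ge1$, and we know of no better bound in the literature.
\end{remark}

\begin{remark}
There is no reason for a Noether--Lefschetz subvariety to lift to characteristic $0$, and the complex proofs do not carry over as they stand.
In characteristic $p$, the Hodge class of a line bundle does not determine it, and if $p\mid d$, the partial derivatives of the equation of a smooth surface can have common zeros.
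\end{remark}

Our main observation is that the Cartier operator converts first-order information about a line bundle $L$ directly into curves.
When $B$ is large, the Hodge class of $L$ is annihilated by polynomials of low degree; this part follows the infinitesimal method of \cite{CGGH83,Gre89,Voi88}.
Each such polynomial gives a connection on $L$ with poles along a surface of low degree.
We show that the connection can be corrected to one that is locally logarithmic, so that $L$ becomes a $p$th power, up to a multiple of $H$, once the poles are removed.
This leads to the following.

\begin{theorem}\label{T:main}
Let $k$ be of characteristic $p>0$, and let $B$ be a Noether--Lefschetz subvariety.
\begin{enumerate}[\upshape (a)]
\item We have $\codim B\ge d-3$.
\item If $d\ge5$ and $\codim B\le 2d-7$, then $B\subset\Sigma_1$ or $B=\Sigma_2$.
\end{enumerate}
\end{theorem}

\begin{example}
The obstructions to deforming a line bundle on a surface $X$ lie in $H^2(X,\OO_X)$, so every Noether--Lefschetz component has codimension at most $\binom{d-1}{3}$.
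Hence for quintics in any characteristic, every component other than $\Sigma_1$ and $\Sigma_2$ has codimension exactly $4$.
\end{example}

\begin{example}
If $k=\overline{\F}_p$ and $d$ is even, the Tate conjecture predicts that every closed point of $U$ is a Noether--Lefschetz subvariety; see the introduction of \cite{Ji24}.
This is why our definitions refer to generic points.
\end{example}

\begin{remark}
Theorem~\ref{T:main} implies Theorem~\ref{T:complex}, by spreading out and reducing modulo a large prime.
\end{remark}

\subsection{Curves of small degree}

Over $\C$, Otwinowska described the components of codimension at most $bd$ for $d$ large compared with $b$ \cite{Otw03,Otw04}.
For surfaces in $\PP^3$, \cite[Th\'eor\`eme~1]{Otw04} says that if $d\ge C(\varepsilon)\,b^8$, then a class defining such a component is a combination of $H$ and the components of a curve of degree at most $(1+\varepsilon)b$.
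She conjectured that a bound on $d$ linear in $b$ should suffice.
We prove the characteristic $p$ counterpart of her theorem, with a linear bound.

\begin{theorem}\label{T:quadratic}
Let $k$ be of characteristic $p>0$, and let $B$ be a Noether--Lefschetz subvariety of codimension $c\le d^2/36$.
Then $X_B$ contains a reduced curve $\Gamma$ such that
\begin{enumerate}[\upshape (i)]
\item $H$ and the irreducible components of $\Gamma$ generate a subgroup of $\Pic X_B$ whose index is finite and prime to $p$; and
\item the degree $\delta$ of $\Gamma$ satisfies $\delta\le 2c/d$ and $\delta\bigl(d-\tfrac32(\delta+1)\bigr)\le c$.
\end{enumerate}
In particular, $\Pic X_B$ has rank at most $1+2c/d$.
\end{theorem}

\begin{example}
Let $b\ge1$ be an integer, and suppose that $c\le bd$ and $d\ge36b$.
Then (ii) gives $\delta\le(1+O(b/d))\,b$.
If also $d>\tfrac32(b+1)(b+2)$, it gives $\delta\le b$.
\end{example}

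\begin{corollary}\label{C:finite}
In characteristic $p>0$, only finitely many Noether--Lefschetz components have codimension at most $d^2/36$.
\end{corollary}

\begin{remark}
We have not optimized the constant $36$, and we do not know whether Corollary~\ref{C:finite} extends to codimension $\varepsilon d^3$.
Over $\C$, Harris conjectured finiteness in codimension less than $\binom{d-1}{3}$, and Voisin disproved this \cite{Voi91}.
\end{remark}

\subsection{Structure of the article}
Section~\ref{S:cone} attaches to $B$ an Artinian ring $M$ that controls line bundles and $2$-forms on $X_B$.
Section~\ref{S:Cartier} recalls the Cartier operator.
The main step is Section~\ref{S:connections}, which passes from annihilators to curves.
Section~\ref{S:Hilbert} estimates the Hilbert function of $M$.
Theorems \ref{T:main} and~\ref{T:quadratic} are then proved in Sections \ref{S:lines} and~\ref{S:quadratic}.

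\section{Notation}

From now on, $k$ has characteristic $p>0$, and $B\subset U$ is a subvariety of codimension $c$.
Let $K$ be a separable closure of the function field of the affine cone over $B$, and let $\Kbar$ be an algebraic closure of $K$.
Let $S=K[x_0,x_1,x_2,x_3]$, and let $F\in S_d$ be the tautological form.
It defines a smooth surface $X\subset\PP^3_K$.
Since $H^1(X,\OO_X)=0$, the Picard scheme of $X$ is \'etale, so $\Pic X=\Pic X_\Kbar=\Pic X_B$.
This group is finitely generated.
For a closed subset $Z\subsetneq X_\Kbar$, let $\langle H,Z\rangle\subset\Pic X$ be the subgroup generated by $H$ and the integral curves contained in $Z$.

Let $Y\subset\Aff^4_K-\{0\}$ be the punctured cone over $X$.
Differential forms on $\Aff^4$ and on $Y$ are graded, with $x_m$ and $dx_m$ in degree $1$.
A \defi{polynomial} differential form is one that is regular on $\Aff^4$.
For $G\in S$, write $\Aff^4_G$ and $Y_G$ for the open sets where $G\ne0$.
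The common zero set of a collection $J$ of polynomials is $V(J)$.

\section{Differential forms on the cone}\label{S:cone}

Let $D_1,\dots,D_r$ be a $K$-basis of the $k$-derivations of $K$.
Since $k$ is perfect, $r=\dim S_d-c$.
Let these derivations act on polynomials through the coefficients, and define
\[
 M=S\Big/\Bigl(F,\ \frac{\partial F}{\partial x_0},\dots,\frac{\partial F}{\partial x_3},\ D_1F,\dots,D_rF\Bigr).
\]
Let $M_j^\vee=\Hom_K(M_j,K)$.
The direct sum of the $M_j^\vee$ is an $S$-module under $(G\varphi)(P)=\varphi(GP)$.

\begin{lemma}\label{L:M}
We have $\dim M_d\le c$, and the elements of degree $d$ in the ideal defining $M$ have no common zero in $\PP^3_\Kbar$.
\end{lemma}

\begin{proof}
A $k$-derivation of $K$ is determined by its values on the coefficients of $F$, so $D_1F,\dots,D_rF$ are linearly independent.
The second statement holds because $X$ is smooth.
\end{proof}

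In the next lemma, parts (a) and (b) concern differentials over $k$, and part (c) concerns differentials over $\Kbar$.

\begin{lemma}\label{L:cohomology}
\hfill
\begin{enumerate}[\upshape (a)]
\item There are isomorphisms $H^1(Y,\Omega^1_{Y/k})_m\simeq M_{2d-4-m}^\vee$, compatible with multiplication by $S$.
\item If $M_{3d-4-m}=0$, then every element of $H^0(Y,\Omega^2_{Y/k})_m$ is the restriction of a polynomial $2$-form of degree $m$.
\item Every regular $1$-form on $Y_\Kbar$ is the restriction of a polynomial $1$-form.
A polynomial $1$-form or $2$-form of degree less than $d$ that restricts to $0$ on $Y_\Kbar$ is $0$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $H^0(Y,\OO_Y)=S/(F)$ and $H^1(Y,\OO_Y)=0$.
By Serre duality, $H^2(Y,\OO_Y)_m$ is dual to $(S/(F))_{d-4-m}$.
Let $E^q$ be the restriction of $\Omega^q_{\Aff^4_K/k}$ to $Y$; it is a free $\OO_Y$-module.
The section $dF$ of $E^1$ vanishes nowhere, so wedging with it gives exact sequences
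\begin{gather}
 0\to\OO_Y\to E^1\to\Omega^1_{Y/k}\to0, \label{E:one}\\
 0\to\Omega^1_{Y/k}\to E^2\to\Omega^2_{Y/k}\to0, \label{E:two}
\end{gather}
in which the first maps raise degrees by $d$.

(a) By \eqref{E:one}, $H^1(Y,\Omega^1_{Y/k})_m$ is the subspace of $H^2(Y,\OO_Y)_{m-d}$ annihilated by the coordinates of $dF$.
These coordinates are the partial derivatives of $F$ and the $D_iF$.

(b) By \eqref{E:two}, the obstruction to lifting to $H^0(Y,E^2)$ lies in $H^1(Y,\Omega^1_{Y/k})_{m-d}\simeq M^\vee_{3d-4-m}$.

(c) The same sequences exist for differentials over $\Kbar$.
The first gives the statement about regular $1$-forms.
Together they show that a polynomial $1$-form or $2$-form restricting to $0$ can be written as $F\omega+dF\wedge\omega'$ with $\omega$ and $\omega'$ polynomial.
\end{proof}

Let $L\in\Pic X$.
Choose a finite affine open cover of $X$ trivializing $L$, and let $(Y_i)$ be its preimage in $Y$.
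The transition functions $g_{ij}$ are units of degree $0$ on $Y_i\cap Y_j$.
By Lemma~\ref{L:cohomology}(a), the cocycle $(\dlog g_{ij})$ with values in $\Omega^1_{Y/k}$ defines an element
\[
 \varphi_L\in M^\vee_{2d-4}.
\]

\begin{lemma}\label{L:connection}
Let $G\in S_e$ be nonzero, with $1\le e<d$.
Suppose that $G\varphi_L=0$ and $M_{3d-4-2e}=0$.
Then over $\Kbar$ there are $1$-forms $\theta_i$ of degree $0$ on $Y_i\cap Y_G$, and a polynomial $2$-form $\beta$ of degree $2e$, such that $G\theta_i$ is regular on $Y_i$ and
\[
 \theta_j-\theta_i=\dlog g_{ij},\qquad d\theta_i=\beta/G^2\quad\text{on $Y$.}
\]
\end{lemma}

\begin{proof}
Since $G\varphi_L=0$, we have $G\dlog g_{ij}=\tau_j-\tau_i$ with $\tau_i\in H^0(Y_i,\Omega^1_{Y/k})_e$.
Let $\theta_i=\tau_i/G$.
The regular $2$-forms $G^2d\theta_i=G\,d\tau_i-dG\wedge\tau_i$ agree on overlaps, so by Lemma~\ref{L:cohomology}(b) they come from a polynomial form $\beta$.
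Now pass from differentials over $k$ to differentials over $\Kbar$.
\end{proof}

\begin{remark}
The form $G^2d\theta_i$ plays the role of the second-order invariants that Voisin \cite{Voi89,Voi90} and Otwinowska \cite{Otw03,Otw04} obtain over $\C$ by differentiating periods.
The idea of passing from $G$ to $G^2$ at this point is theirs.
\end{remark}

\section{The Cartier operator}\label{S:Cartier}

In this section and the next, all varieties and differential forms are over $\Kbar$.
We recall some standard facts; see \cite[Chapitre~0, \S2]{Ill79} and \cite[III.4]{Mil80}.

On a smooth variety $V$, the Cartier operator $\Car$ sends closed $q$-forms to $q$-forms.
It is additive, commutes with pullback, fixes $\dlog f$, and satisfies $\Car(f^p\omega)=f\,\Car\omega$.
If $V$ is affine, its kernel consists of the exact forms.
Two consequences will be used often:
\begin{itemize}
\item if $\omega$ is closed and $G^p\omega$ is regular, then $G\,\Car\omega$ is regular;
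\item on a $\G_m$-stable open subset of $\Aff^4$ or $Y$, the operator $\Car$ sends degree $m$ to degree $m/p$, and is zero in degrees not divisible by $p$.
\end{itemize}

Let $Z^1$ be the sheaf of closed $1$-forms, and let $\nu$ be the \'etale sheaf $\OO^\times/\OO^{\times p}$.
There are exact sequences
\begin{gather}
 0\to\nu\xrightarrow{\ \dlog\ }Z^1\xrightarrow{\ 1-\Car\ }\Omega^1\to0, \label{E:nu}\\
 0\to\Pic V/p\Pic V\to H^1(V,\nu)\to H^2(V,\G_m)[p]\to0. \label{E:Kummer}
\end{gather}
The sheaves $Z^1$ and $\Omega^1$ are acyclic on affine schemes.
Therefore $H^1(V,\nu)$ is computed by the total \v Cech complex of $Z^1\to\Omega^1$ for any affine open cover of $V$.

The following criterion is an open version of the one used by Ogus \cite{Ogu79} to compare $\Pic/p$ with de Rham cohomology.

\begin{lemma}\label{L:criterion}
Let $Z\subsetneq X$ be closed, and let $Y^\circ\subset Y$ be the preimage of $X-Z$.
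Suppose that there are closed $1$-forms $\kappa_i$ on $Y_i\cap Y^\circ$ with $\Car\kappa_i=\kappa_i$ and $\kappa_j-\kappa_i=\dlog g_{ij}$.
Then $L\in p\Pic X+\langle H,Z\rangle$.
\end{lemma}

\begin{proof}
By \eqref{E:nu}, the class of $L$ in $H^1(Y^\circ,\nu)$ is zero.
By \eqref{E:Kummer}, the pullback of $L$ to $Y^\circ$ is a $p$th power.
Finally, $Y^\circ$ is the $\G_m$-torsor over $X-Z$ attached to $H$, so $\Pic Y^\circ=\Pic X/\langle H,Z\rangle$.
\end{proof}

\begin{lemma}\label{L:purity}
Let $G$ and $G'$ be coprime homogeneous polynomials.
Let $\eta$, $\eta'$, $w$ be $1$-forms of degree $0$ on $\Aff^4_G$, $\Aff^4_{G'}$, $\Aff^4_{GG'}$, respectively.
Suppose that $w$ is closed and $(1-\Car)w=\eta-\eta'$.
Then there are closed $1$-forms $z$ on $\Aff^4_G$ and $z'$ on $\Aff^4_{G'}$ such that
\[
 w=z-z',\qquad \eta=(1-\Car)z,\qquad \eta'=(1-\Car)z'.
\]
\end{lemma}

\begin{proof}
Let $W=\Aff^4_G\cup\Aff^4_{G'}$.
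The triple $(w,\eta,\eta')$ is a cocycle, so it defines a class in $H^1(W,\nu)$.
Purity for the Brauer group says that removing a closed subset of codimension at least $2$ from a regular noetherian scheme does not change $H^2(-,\G_m)$ \cite[Theorem~1.1]{Ces19}.
Also $\Pic W=0$.
So by \eqref{E:Kummer}, our class comes from $H^1(\Aff^4,\nu)$, where it is represented by a polynomial $1$-form $\eta_0$.
This means that there are closed forms $z$ and $z'$ with
\[
 w=z-z',\qquad \eta=\eta_0+(1-\Car)z,\qquad \eta'=\eta_0+(1-\Car)z'.
\]
Take the degree $0$ parts of these equations.
That of $\eta_0$ is zero, and taking degree $0$ parts commutes with $\Car$.
\end{proof}

\section{From annihilators to curves}\label{S:connections}

\begin{proposition}\label{P:linear}
Let $x\in S_1$ be nonzero.
If $x\varphi_L=0$ and $M_{3d-6}=0$, then
\[
 L\in p\Pic X+\langle H,X\cap V(x)\rangle.
\]
\end{proposition}

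\begin{proof}
Choose $\theta_i$ and $\beta$ by Lemma~\ref{L:connection}.
Let $\iota$ denote contraction with the Euler vector field, which is tangent to $Y$.
Since $\iota(\dlog g_{ij})=0$, the functions $\iota(x\theta_i)$ glue to a regular function of degree $1$ on $Y$, that is, to a linear form $\ell$.
Subtract $d\ell/x$ from each $\theta_i$, and adjust $\beta$ accordingly.
Now $\iota\theta_i=0$, so $\theta_i$ is pulled back from an open subset of $X$.

It follows that $\iota\beta$ restricts to $0$ on $Y$.
It has degree $2$, so it is $0$ by Lemma~\ref{L:cohomology}(c).
But $\beta$, being of degree $2$, is a linear combination of the $dx_m\wedge dx_n$ with constant coefficients, and the forms $x_m\,dx_n-x_n\,dx_m$ for $m<n$ are linearly independent.
Thus $\beta=0$, and $\theta_i$ is closed.

The forms $x(\theta_i-\Car\theta_i)$ are regular on $Y_i$.
They agree on overlaps because $\Car$ fixes $\dlog g_{ij}$.
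By Lemma~\ref{L:cohomology}(c), they glue to the restriction of $d\ell'$ for a linear form $\ell'$.
Since $\theta_i-\Car\theta_i$ is pulled back from $X$, applying $\iota$ gives $\ell'=0$.
Hence $\Car\theta_i=\theta_i$, and Lemma~\ref{L:criterion} applies.
\end{proof}

For an annihilator of higher degree, the curvature $\beta$ need not vanish.
A second annihilator makes up for this.

\begin{proposition}\label{P:two}
Let $G,G'\in S_e$ be coprime, with $e\ge1$ and $4e<d$.
If $G\varphi_L=G'\varphi_L=0$ and $M_{3d-4-2e}=0$, then
\[
 L\in p\Pic X+\langle H,X\cap V(G,G')\rangle.
\]
\end{proposition}

\begin{proof}
Apply Lemma~\ref{L:connection} to obtain $\theta_i,\beta$ for $G$ and $\theta_i',\beta'$ for $G'$.
Each construction below that involves $G$ has a primed counterpart involving $G'$.

\emph{Step 1: the curvature is closed on $\Aff^4_G$.}
The forms $GG'(\theta_i-\theta_i')$ are regular and agree on overlaps, so they come from a polynomial $1$-form $\gamma$ of degree $2e$.
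The identity
\begin{equation}\label{E:gamma}
 d\Bigl(\frac{\gamma}{GG'}\Bigr)=\frac{\beta}{G^2}-\frac{\beta'}{G'^2}
\end{equation}
holds on $Y$.
After multiplication by $(GG')^2$ it concerns polynomial $2$-forms of degree $4e<d$, so by Lemma~\ref{L:cohomology}(c) it holds on $\Aff^4_{GG'}$.
Therefore $d(\beta/G^2)=d(\beta'/G'^2)$.
This $3$-form is regular outside the codimension $2$ set $V(G,G')$, so it is polynomial.
It has degree $0$, so it is $0$.

\emph{Step 2: the curvature is exact on $\Aff^4_G$.}
By Step~1, $G^{p-2}\beta$ is a closed polynomial $2$-form, of degree $pe$.
Its restriction to $Y_i$ is $d(G^p\theta_i)$, which is exact.
Hence the polynomial form $\Car(G^{p-2}\beta)$, of degree $e$, restricts to $0$ on $Y$, and is $0$ by Lemma~\ref{L:cohomology}(c).
Thus $G^{p-2}\beta=d\zeta$ for a polynomial $1$-form $\zeta$ of degree $pe$.
Equivalently, $\beta/G^2=d(\zeta/G^p)$.
Define
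\[
 \vartheta_i=\theta_i-\frac{\zeta}{G^p}\quad\text{on $Y_i\cap Y_G$},
 \qquad
 w=\frac{\gamma}{GG'}-\frac{\zeta}{G^p}+\frac{\zeta'}{G'^p}\quad\text{on $\Aff^4_{GG'}$}.
\]
The $\vartheta_i$ are closed, $w$ is closed by \eqref{E:gamma}, and $w$ restricts to $\vartheta_i-\vartheta_i'$.

\emph{Step 3: applying $1-\Car$.}
Since $G^p\vartheta_i$ is regular on $Y_i$, so is $G(\theta_i-\Car\vartheta_i)$.
These forms agree on overlaps, so they come from a polynomial $1$-form $\sigma$ of degree $e$.
Let
\[
 \eta=\frac{\sigma}{G}-\frac{\zeta}{G^p}.
\]
Then $\eta$ restricts to $(1-\Car)\vartheta_i$.
Consequently the form
\[
 (1-\Car)w-\eta+\eta'=\frac{\gamma}{GG'}-\Car w-\frac{\sigma}{G}+\frac{\sigma'}{G'}
\]
restricts to $0$ on $Y$.
Since $(GG')^pw$ is polynomial, the right side becomes a polynomial $1$-form of degree $2e$ after multiplication by $GG'$.
By Lemma~\ref{L:cohomology}(c), it is $0$.

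\emph{Step 4: gluing.}
By Step~3, Lemma~\ref{L:purity} applies, and gives closed forms $z$ and $z'$.
The closed forms $\vartheta_i-z$ on $Y_i\cap Y_G$ and $\vartheta_i'-z'$ on $Y_i\cap Y_{G'}$ are fixed by $\Car$.
They agree where both are defined, since $w=z-z'$.
So they glue to a form $\kappa_i$ on $Y_i-V(G,G')$, and $\kappa_j-\kappa_i=\dlog g_{ij}$.
Apply Lemma~\ref{L:criterion}.
\end{proof}

\section{Hilbert functions}\label{S:Hilbert}

It remains to produce annihilators and to show that $M$ vanishes in high degree.
Both are questions of linear algebra, so in this section we extend scalars from $K$ to $\Kbar$.
The use of Gorenstein quotients together with the next theorem goes back to \cite{Gre89,Voi88}; see also \cite{Otw03,Klo22}.

\begin{theorem}[Macaulay, Gotzmann, Green]\label{T:MGG}
Let $N=S/J$ for a homogeneous ideal $J$, and let $j\ge1$.
\begin{enumerate}[\upshape (a)]
\item If $\dim N_j\le j$, then $\dim N_{j+1}\le\dim N_j$.
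If moreover equality holds and $N_j\ne0$, then $V(J_j)\subset\PP^3$ is nonempty.
\item If $0\le t<j$ and $\dim N_j<(t+1)(j+1-t/2)$, then $\dim(N/\ell N)_j\le t$ for a general linear form $\ell$.
\end{enumerate}
\end{theorem}

\begin{proof}
Part (a) is a special case of Macaulay's bound and Gotzmann's persistence theorem \cite[Theorems 4.2.10 and~4.3.3]{BH98}, applied to the ideal generated by $J_j$.
In (b), the bound equals $\sum_{i=j-t}^{j}\binom{i+1}{i}$.
Hence the $j$th Macaulay representation of $\dim N_j$ has at most $t$ terms of the form $\binom{i+1}{i}$, and its other nonzero terms have the form $\binom{i}{i}$.
Now apply Green's restriction theorem \cite[Theorem~4.2.12]{BH98}.
All three theorems are valid in every characteristic.
\end{proof}

For a nonzero $\varphi\in M_n^\vee$, let $I(\varphi)\subset S$ be its annihilator, and let $A(\varphi)=S/I(\varphi)$.
This ring is a quotient of $M$, and $(P,Q)\mapsto\varphi(PQ)$ is a perfect pairing between its parts of degrees $j$ and $n-j$.

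\begin{lemma}\label{L:nonzero}
Let $A=A(\varphi)$ with $0\ne\varphi\in M_n^\vee$, and let $\ell$ be a linear form.
Then $(A/\ell A)_j\ne0$ for $0\le j\le\min(n/2,\,n-d+1)$.
\end{lemma}

\begin{proof}
Suppose that $(A/\ell A)_j=0$; then $j\ge1$.
Multiplication $\ell\colon A_i\to A_{i+1}$ is surjective for $i\ge j-1$, and hence by duality injective for $i\le n-j$.
In particular it is bijective for $i=j-1$ and $i=j$.
Define endomorphisms $u_m=\ell^{-1}x_m$ of the nonzero space $A_{j-1}$.
They commute, because $\ell^2u_mu_{m'}=x_mx_{m'}$.
Let $a$ be a common eigenvector, with eigenvalues $\xi=(\xi_0,\dots,\xi_3)$.
Then $Qa=Q(\xi)\,\ell^{\deg Q}a$ for every homogeneous $Q\in S$.

By duality, $Qa\ne0$ for some $Q$ of degree $n-j+1\ge d$.
Thus $\xi\ne0$ and $\ell^da\ne0$.
It follows that every element of $I(\varphi)_d$ vanishes at $\xi$.
This contradicts Lemma~\ref{L:M}.
\end{proof}

\begin{lemma}\label{L:growth}
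Suppose that $1\le t<d$ and $c<(t+1)(d+1-t/2)$.
Then
\begin{enumerate}[\upshape (a)]
\item $(M/\ell M)_{d+t}=0$ for a general linear form $\ell$;
\item $\dim M_j\le c+t(t-1)/2$ for all $j\ge d$; and
\item $M_{2d+2t}=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Theorem~\ref{T:MGG}(b), $\dim(M/\ell M)_d\le t$.
By Theorem~\ref{T:MGG}(a) and Lemma~\ref{L:M}, the Hilbert function of $M/\ell M$ decreases strictly from degree $d$ until it reaches $0$.
This gives (a).
It also gives (b), since $\dim M_j\le\dim M_{j-1}+\dim(M/\ell M)_j$.
If $\varphi\in M^\vee_{2d+2t}$ were nonzero, Lemma~\ref{L:nonzero} with $j=d+t$ would contradict (a).
\end{proof}

\begin{lemma}\label{L:linear form}
Suppose that $d\ge5$ and $c\le2d-7$.
Then $M_{3d-6}=0$, and every $\varphi\in M^\vee_{2d-4}$ is annihilated by a nonzero linear form.
\end{lemma}

\begin{proof}
Lemma~\ref{L:growth} applies with $t=1$.
If $d\ge8$, its part (c) gives $M_{3d-6}=0$.
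If $d\le7$, then $c\le d$, so $M_{d+c}=0$ by Theorem~\ref{T:MGG}(a) and Lemma~\ref{L:M}; here $d+c<3d-6$.

Let $\ell$ be a general linear form, so that $(M/\ell M)_{d+1}=0$.
By duality, for any nonzero $\psi\in M_n^\vee$, multiplication by $\ell$ from $A(\psi)_{j-1}$ to $A(\psi)_j$ is injective for $j\le n-d$.
Thus
\begin{equation}\label{E:sum}
 \dim A(\psi)_j=\sum_{i=0}^j\dim\bigl(A(\psi)/\ell A(\psi)\bigr)_i\qquad\text{for $j\le n-d$.}
\end{equation}

Suppose that no nonzero linear form annihilates $\varphi$.
Write $I=I(\varphi)$, $A=A(\varphi)$, $h_i=\dim(A/\ell A)_i$, and $s=d-4$.
By \eqref{E:sum} and duality,
\[
 h_0+\dots+h_s=\dim A_s=\dim A_d\le2s+1.
\]
Since $h_0=1$ and $h_1=3$, we have $s\ge2$ and $h_i\le1$ for some $i$ with $2\le i\le s$.
Theorem~\ref{T:MGG}(a) and Lemma~\ref{L:nonzero} then give $h_s=h_{s+1}=1$.
By Theorem~\ref{T:MGG}(a) again, $I+(\ell)$ agrees in degree $s$ with the ideal of a point $\xi\in\PP^3$, and hence also in degree $s+1$.
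So a general plane meets $V(I_{s+1})$ in exactly one point.
Therefore $V(I_{s+1})$ contains a line $\Lambda$, and $\xi=\Lambda\cap V(\ell)$.

The ideal $I_\Lambda$ of this line contains $I_{s+1}$, and hence $I_s$.
Let $\mathfrak n$ be its image in $A$.
Then
\begin{equation}\label{E:n}
 \dim\mathfrak n_s=\dim A_s-(s+1)\le s,\qquad\text{and}\qquad \mathfrak n_{s+1}=\ell\,\mathfrak n_s.
\end{equation}
To see the last equality, take $P\in(I_\Lambda)_{s+1}$.
It vanishes at $\xi$, so $P\equiv\ell Q\pmod{I_{s+1}}$ for some $Q\in S_s$; then $\ell Q\in I_\Lambda$, so $Q\in I_\Lambda$.

Choose a nonzero linear form $x\in I_\Lambda$.
By assumption, $x\varphi$ is a nonzero element of $M^\vee_{2d-5}$.
Let $A'=A(x\varphi)$.
Multiplication by $x$ identifies $A'_j$ with $xA_j\subset\mathfrak n_{j+1}$.
By \eqref{E:sum} and Lemma~\ref{L:nonzero}, $\dim A'_{s-1}\ge s$.
So \eqref{E:n} gives $xA_{s-1}=\mathfrak n_s$, and then $xA_s\subset\mathfrak n_{s+1}=\ell xA_{s-1}$.
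In other words, $(A'/\ell A')_s=0$.
This contradicts Lemma~\ref{L:nonzero} with $n=2d-5$ and $j=s$.
\end{proof}

\section{Surfaces containing a plane curve}\label{S:lines}

If $\Gamma$ is an integral curve of degree $\delta\le d-2$ on a smooth surface of degree $d$, then the adjunction formula and the bound $p_a(\Gamma)\le\binom{\delta-1}{2}$ give
\begin{equation}\label{E:negative}
 \Gamma^2=2p_a(\Gamma)-2-(d-4)\delta\le\delta(\delta+1-d)<0.
\end{equation}
In particular, a surface containing such a curve has Picard number at least $2$.

For $1\le t\le d/2$, let $\Sigma_t\subset U$ be the closed set of surfaces containing a plane curve of degree $t$, possibly singular.

\begin{lemma}\label{L:plane curves}
For $t\ge2$, we have $\codim\Sigma_t\ge t(d-t)-3$.
The sets $\Sigma_1$ and $\Sigma_2$ are Noether--Lefschetz subvarieties, of codimensions $d-3$ and $2d-7$.
\end{lemma}

\begin{proof}
A plane curve of degree $t$ imposes $td-t(t-3)/2$ linear conditions on forms of degree $d$.
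Such curves form an irreducible family, of dimension $4$ if $t=1$ and $3+t(t+3)/2$ if $t\ge2$.
This gives the lower bounds for the codimensions, and shows that $\Sigma_t$ is irreducible if nonempty.

For $t\le2$, it is nonempty by Bertini's theorem for surfaces containing a given smooth curve \cite{KA79}.
By \eqref{E:negative}, a surface in $\Sigma_1$ or $\Sigma_2$ has Picard number at least $2$, and its lines and smooth conics do not move, so they are finite in number.
Hence the dimension count is exact.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:main}]
Suppose that either $d\ge5$ and $c\le2d-7$, or $d=4$ and $c=0$.
By Lemma~\ref{L:plane curves}, both parts of the theorem will follow if we show that $B$ is contained in $\Sigma_1$ or $\Sigma_2$.

The group $\Pic X/\Z H$ is finitely generated of positive rank, so there exists $L\in\Pic X$ outside $p\Pic X+\Z H$.
We have $M_{3d-6}=0$, and $x\varphi_L=0$ for some nonzero $x\in S_1$.
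Indeed, for $d\ge5$ this is Lemma~\ref{L:linear form}, and for $d=4$ it holds because $M_4=0$.
Proposition~\ref{P:linear} now shows that $\langle H,X\cap V(x)\rangle\ne\Z H$.
So the restriction of $F$ to the plane $V(x)$ factors over $\Kbar$.
Thus $B\subset\Sigma_t$ for some $t\le d/2$.
If $t\ge3$, then $d\ge6$, and Lemma~\ref{L:plane curves} gives $c\ge3d-12>2d-7$, a contradiction.
\end{proof}

\section{Proof of the theorem on curves of small degree}\label{S:quadratic}

\begin{lemma}\label{L:projection}
Let $\Gamma\subset\PP^3_\Kbar$ be a reduced curve of degree $\delta$.
\begin{enumerate}[\upshape (a)]
\item The curve $\Gamma$ imposes at least $\binom{j+2}{2}$ conditions on forms of degree $j$ if $j<\delta$, and at least $\delta j-\delta(\delta-3)/2$ conditions if $j\ge\delta$.
\item If $\Gamma\subset X_\Kbar$ and $\delta\le d$, then $\delta\bigl(d-\tfrac32(\delta+1)\bigr)\le c$.
\end{enumerate}
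\end{lemma}

\begin{proof}
On each component of $\Gamma$, choose a point $y$ at which $\Gamma$ is smooth.
Choose $a\in\PP^3(k)$ outside the cones over $\Gamma$ with these vertices; this is possible because $\PP^3(k)$ is Zariski dense.
Each line $ay$ meets $\Gamma$ only at $y$, and is not tangent there.
So projection from $a$ maps $\Gamma$ birationally onto a plane curve of degree $\delta$.
The Hilbert function of that plane curve gives (a).

For (b), choose a second center $a'\in\PP^3(k)$ in the same way, outside the cone over $\Gamma$ with vertex $a$.
The cones with vertices $a$ and $a'$ have no common component, so $\Gamma$ is a union of components of their intersection.
Each cone is given by a ternary form of degree $\delta$.
Hence $\Gamma$ is defined over an algebraically closed field of transcendence degree at most $\delta(\delta+3)$ over $k$.
By (a), $F$ lies in a linear subspace defined over this field and of codimension at least $\delta d-\delta(\delta-3)/2$.
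The coefficients of $F$ have transcendence degree $\dim S_d-c$ over $k$, so
\[
 c\ge\delta d-\delta(\delta-3)/2-\delta(\delta+3)=\delta\bigl(d-\tfrac32(\delta+1)\bigr).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:quadratic}]
By Theorem~\ref{T:main}(a), $d-3\le c\le d^2/36$, so $d\ge33$.

We first define $\Gamma$.
By Lemma~\ref{L:projection}(b), a reduced curve in $X_\Kbar$ of degree $\delta\le d/4$ satisfies (ii), since $d-\frac32(\delta+1)\ge d/2$.
In particular, its degree is at most $d/18$.
Let $\Gamma$ be such a curve of largest degree, allowing $\Gamma$ to be empty.
Any integral curve in $X_\Kbar$ of degree at most $d/4$ is then a component of $\Gamma$, because its union with $\Gamma$ has degree at most $d/9$.

Let $t=\lfloor2c/d\rfloor$.
Then $1\le t\le d/18$ and $c<(t+1)d/2$, so Lemma~\ref{L:growth} applies.
Let $c'=c+t(t-1)/2$, and let $e$ be the least positive integer with $\binom{e+2}{2}>c'$.
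Since $t^2/2\le2c^2/d^2\le c/18$, we have
\[
 e^2<2c'\le\frac{19}{9}\,c\le\frac{19}{324}\,d^2<\frac{d^2}{16}.
\]
Thus $4e<d$, and $2e+2t<d/2+d/9<d-4$.
By Lemma~\ref{L:growth}(c), $M_{3d-4-2e}=0$.

Let $L\in\Pic X$, and let $I\subset S$ be the annihilator of $\varphi_L$.
By duality and Lemma~\ref{L:growth}(b),
\[
 \dim(S/I)_e=\dim(S/I)_{2d-4-e}\le c'<\binom{e+2}{2};
\]
this is also true if $\varphi_L=0$.
By Lemma~\ref{L:projection}(a), every integral curve in $V(I_e)\subset\PP^3_\Kbar$ has degree at most $e$.
In particular, $V(I_e)$ contains no surface.
Since $K$ is infinite, we can choose coprime $G,G'\in I_e$ such that every curve in $X_\Kbar\cap V(G,G')$ lies in $V(I_e)$, and hence in $\Gamma$.
Proposition~\ref{P:two} gives $L\in p\Pic X+\langle H,\Gamma\rangle$.

This holds for every $L$, so the finitely generated group $\Pic X/\langle H,\Gamma\rangle$ is $p$-divisible.
It is therefore finite of order prime to $p$.
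\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:finite}]
Let $\Sigma\subset U$ be the set of surfaces containing an integral curve of degree at most $d/18$.
Such curves have only finitely many Hilbert polynomials, so $\Sigma$ is closed by properness of the Hilbert scheme.
By \eqref{E:negative}, each irreducible component of $\Sigma$ is a Noether--Lefschetz subvariety.
By Theorem~\ref{T:quadratic}, a Noether--Lefschetz component of codimension at most $d^2/36$ is contained in $\Sigma$.
By maximality, it is one of the finitely many irreducible components of $\Sigma$.
\end{proof}

\end{document}
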